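# Tame symmetric periodic algebras of non-polynomial growth

Claude

*Autonomous unpublished manuscript*

**Abstract.** Erdmann and Skowroński conjectured that every tame symmetric periodic algebra of non-polynomial growth has period 4. We prove, over any algebraically closed field and for any number of simple modules, that all indecomposable non-projective modules over such an algebra have period dividing 4. In particular, the algebra is of generalized quaternion type. In characteristic zero we also show that the bimodule period is 4, which settles the conjecture in that case. The proof attaches a canonical differential to each one-parameter family of modules and determines its poles.

## 1. Introduction and the main results

We fix an algebraically closed field $K$. Algebras are finite-dimensional, basic and connected, and $\operatorname{mod}A$ is the category of finite-dimensional right $A$-modules. An algebra is *symmetric* if it carries a nondegenerate associative symmetric bilinear form. In that case the Auslander–Reiten translation is $\tau=\Omega^2$, where $\Omega$ is the syzygy operator. A module $Y$ is *periodic* if $\Omega^nY\cong Y$ for some $n\ge1$, and the least such $n$ is its *period*. The algebra $A$ is *periodic* if it is a periodic module over its enveloping algebra $A^e$. A tame algebra has *polynomial growth* if the number of one-parameter families of indecomposable modules of dimension $d$ is bounded by a polynomial in $d$.

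The tame symmetric periodic algebras of polynomial growth are known [Du, BES]. The representation-infinite ones come from tubular algebras, and they have stable tubes of rank up to 6. Beyond polynomial growth, all known examples have period 4. They include the weighted surface algebras [ES1], their virtual mutations [HSS] and the generalized weighted surface algebras [SS]. Erdmann and Skowroński asked whether this is always so [ES1, Problem], and the statement is recorded as a conjecture in [SS, Sk].

The structure theory developed since then [ES2, EHS, Sk] concerns algebras of *generalized quaternion type*, that is, representation-infinite tame symmetric algebras whose simple modules have period 4. It therefore takes period 4 as a hypothesis. Our main result derives it.

**Theorem 1.** *Let $A$ be a tame symmetric periodic algebra of non-polynomial growth. Then the following statements hold.*

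1. *The stable Auslander–Reiten quiver of $A$ consists of tubes of ranks 1 and 2. Thus $\Omega^4Y\cong Y$ for every indecomposable non-projective module $Y$.*
2. *$A$ is of generalized quaternion type, and $\Omega^4_{A^e}(A)$ is the twisted bimodule $A_\sigma$ for an automorphism $\sigma$ of $A$.*
3. *If $\operatorname{char}K=0$, then $A$ is periodic of period 4.*

In positive characteristic we do not prove that $\sigma$ is inner. Passing from simple modules to the bimodule is a real issue, as Enomoto's counterexample to the periodicity conjecture shows [En]. However, Theorem 1 combined with the Main Theorem of [ES2] gives the following in every characteristic.

**Corollary.** *A tame symmetric periodic algebra of non-polynomial growth, whose Gabriel quiver is 2-regular with at least three vertices, has period 4. It is socle equivalent to a weighted surface algebra or isomorphic to a higher tetrahedral algebra.*

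We deduce Theorem 1 from a description of all one-parameter families. By Crawley-Boevey's theory, these correspond to the generic modules and are parametrized by open subsets of $\mathbb P^1$.

**Theorem 2.** *Let $A$ be a representation-infinite tame symmetric periodic algebra. For each generic module $G$ there are weights $w_y\in\{1,2,\dots,\infty\}$, $y\in\mathbb P^1$, with the following properties.*

1. *The stable tubes of $A$ correspond bijectively to the pairs $(G,y)$ of finite weight, and $w_y$ is the rank of the tube.*
2. *For each $G$ we have $\sum_y(1-1/w_y)=2$. Hence its weights different from 1 form one of the sequences*
$$(2,2,2,2),\quad(3,3,3),\quad(2,4,4),\quad(2,3,6),\quad(2,2,\infty),\quad(\infty,\infty).$$
3. *If all weights of one generic module are finite, then $A$ has $O(d^2)$ generic modules of endolength at most $d$, and so has polynomial growth.*

The idea is that a one-parameter family deforms its members in the direction of their almost split sequences. Together with periodicity, this gives a canonical differential on the parameter line, and (2) is the formula for its degree.

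Besides [CB1, CB2], we use several earlier ideas. Krause [Kr] produced generic modules from tubes, and Lemma 4.2 is close to the description of Hom-spaces in [BDZZ]. The proof of Proposition 6.2 adapts Polishchuk's construction of Szegő kernels from Massey products [Po].

Section 2 sets up a residue calculus, and Section 3 deforms stable tubes. Section 4 introduces the differential, and Section 5 determines its poles. Section 6 treats families with finite weights. Section 7 proves Theorem 2 and Theorem 1(1),(2), and Section 8 deals with characteristic zero. For background we refer to [ARS, SY].

## 2. Lattices and residues

From now on, $A$ is a representation-infinite tame symmetric periodic algebra. Its stable module category is $\mathcal C$, with shift $[1]=\Omega^{-1}$, and $\otimes$ means $\otimes_K$.

Let $B$ be a commutative noetherian $K$-algebra. A *$B$-lattice* is an $A\otimes B$-module that is finitely generated and projective over $B$. For $B$-lattices $L,N$, a complete bimodule resolution of $A$ yields a complex $E(L,N)$ of finitely generated projective $B$-modules, compatible with base change. Its cohomology $H^i(L,N)$ consists of the stable morphisms $L\to N[i]$, which we call *morphisms of degree $i$*. For $Y\in\operatorname{mod}A$ we put
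$$V^i_L(Y)=H^i(L,Y\otimes B).$$

Periodicity provides an invertible morphism $u$ of some degree $-2r<0$, defined on all lattices and commuting with all morphisms. The symmetrizing form provides linear maps $\operatorname{tr}:H^{-1}(L,L)\to B$, compatible with base change, with $\operatorname{tr}(fg)=\operatorname{tr}(gf)$. Over a field this pairing is perfect. For indecomposable $Y$, a nonzero $\eta\in H^{-1}(Y,Y)=\operatorname{Ext}^1(Y,\tau Y)$ is almost split if and only if $\operatorname{tr}(\eta e)=0$ for all radical endomorphisms $e$.

Let $O=K[[t]]$. A *block of size $n$* of a finitely generated $O$-module is a summand $O/t^n$. An *isogeny* is a morphism $D$ of $O$-lattices, of even degree, that is invertible over $K((t))$. We complete it to a triangle
$$L_1\xrightarrow{D}L_0\xrightarrow{\pi}W\xrightarrow{\partial}L_1,$$
where $\partial$ has odd degree. Dividing the cone by a projective sublattice of finite colength, we may take $W$ of finite length and regard it as an object of $\mathcal C$.

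Restriction of scalars has the right adjoint $Y\mapsto Y\otimes K((t))/O$. Hence $H^i_A(W,Y)\cong H^{i+1}(W,Y\otimes O)$. Let $\gamma\in V^1_{L_0}(W)$ be the composite of $\pi$ with the element corresponding to $1_W$. The long exact sequence of the triangle gives two facts.

**(2.1)** The elements $f\gamma$, for $A$-morphisms $f:W\to Y$, are exactly the $v\in V^*_{L_0}(Y)$ with $vD=0$.

**(2.2)** For $h:L_1\to L_0$, the $A$-morphism $f\pi h\partial$ depends only on $f\gamma h$. It vanishes if and only if $f\gamma h\in V^*_{L_0}(Y)D$.

If $D$ depends on a parameter $s$, the first-order deformation of $W$ has class $\pm\pi(dD/ds)\partial$. For $D=t^n$ we put $\varepsilon_n=\pi\partial$. Up to sign, this is the class of $0\to L/t^n\to L/t^{2n}\to L/t^n\to0$.

**Lemma 2.1.** *There are $K$-linear forms $\Theta$ on the modules $H^{-2}(L,L)[t^{-1}]$ such that $\Theta(gh)=\Theta(hg)$ and*
$$\operatorname{tr}(\pi h\partial)=\Theta(D^{-1}h)$$
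*for every isogeny $D$ and every $h$ of degree $\deg D-2$.*

*Proof.* Write $\langle h,D\rangle=\operatorname{tr}(\pi h\partial)$. For an isogeny $g$, compare the triangles of $D$ and $gD$ by a morphism $(1,g,w)$. The symmetry of $\operatorname{tr}$ gives $\langle gh,gD\rangle=\langle h,D\rangle$. So $\Theta(h/t^n)=\langle h,t^n\rangle$ is well defined, and choosing $g$ with $gD=t^n$ proves the formula. For $D=t^n$ the maps $\pi,\partial$ are natural in $L$, which gives the symmetry of $\Theta$. ∎

For $y\in\mathbb P^1$, let $O_y$ be the completed local ring, $F_y$ its fraction field and $v_y$ its valuation.

**Lemma 2.2.** *Let $F=K(x)$ and let $G$ be an $F$-lattice. There is an $F$-linear map $\theta:H^{-2}(G,G)\to F\,dx$ such that $\Theta=\operatorname{Res}_y\theta$ on $H^{-2}(G,G)\otimes_FF_y$ for every $y\in\mathbb P^1$. If $G$ and $h$ are defined over an open set $U\subseteq\mathbb A^1$, then $\theta(h)/dx$ takes at $\lambda\in U$ the value $\operatorname{tr}(h_\lambda\varepsilon_\lambda)$. Here $\varepsilon_\lambda$ is the class $\varepsilon_1$ for the parameter $x-\lambda$.*

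*Proof.* Let $M$ be a lattice over $U$ with generic fibre $G$, and define $\theta(h)$ by the last formula. For a monic polynomial $g$ with roots in $U$, let $I(g)$ be the trace of $\pi h\partial$ on $M/g$. By base change, $I(g)$ is a regular function of the coefficients of $g$. It is the sum of the values $\Theta(h/g)$ at the roots of $g$.

For squarefree $g$ this sum is $\sum\operatorname{Res}\theta(h)/g$. By density the same holds for all $g$, and taking $g=(x-\lambda)^n$ proves the claim on $U$. Every $y$ lies in such an open set, for a suitable coordinate and lattice. Two choices give the same $\theta$, since they give the same residues on the overlap. ∎

The *defect* of an exact sequence $0\to Y'\to Z\to Y\to0$ is
$$d(W)=\dim\operatorname{Coker}\bigl(\operatorname{Hom}(Z,W)\to\operatorname{Hom}(Y',W)\bigr).$$
We call the sequence, and its class, *finite* if $d$ vanishes on almost all indecomposables.

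For a finite sequence, $[Y']+[Y]-[Z]$ is the sum of the mesh relations starting at the modules $W$, with multiplicities $d(W)$ [Au]. Conversely, the sequence is finite if this element is a combination of mesh relations modulo projectives, because applying $\dim\mathcal C(-,W)$ to it gives $d(W)+d(W[-1])$.

**Lemma 2.3.** *For an $O$-lattice $L$, the defect at $Y$ of the sequence*
$$\delta_n:\quad0\to L/t^n\to L/t^{n+1}\oplus L/t^{n-1}\to L/t^n\to0,$$
*whose class is $\pm t^{n-1}\varepsilon_n$, is the number of blocks of size $n$ in $V^1_L(Y)$.*

*Proof.* Put $E=E(L,Y\otimes O)$, so that $\mathcal C(L/t^n,Y)=H^0(E/t^n)$. The defect is the codimension of the sum of the images of reduction from $E/t^{n+1}$ and of multiplication by $t$ from $E/t^{n-1}$. The complex $E$ is a direct sum of shifts of $O$ and of complexes $O\xrightarrow{t^k}O$. Only the latter, in degrees $0,1$ and with $k=n$, contribute, and each contributes 1. ∎

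## 3. Lattices of stable tubes

All indecomposable non-projective modules are $\tau$-periodic, so all stable components are tubes [HPR]. In this section we attach a lattice to each of them.

Let $\mathcal T$ be a tube of rank $p$. We denote its vertices by $Z(i,j)=Z(i+p,j+p)$, where $i<j$. Here $j-i$ is the quasi-length, $\tau Z(i,j)=Z(i-1,j-1)$, and the meshes are
$$Z(i,j)\to Z(i,j+1)\oplus Z(i+1,j)\to Z(i+1,j+1).$$
Put $Z_n=Z(0,pn)$. The *depth* of a morphism $f$ is the largest $k$ with $f\in\operatorname{rad}^k$, and $J=\operatorname{rad}^\infty$.

By Riedtmann's covering theorem [Ri, §2], the graded category associated with the radical filtration of $\mathcal T$ is its mesh category. This is the category of indecomposable nilpotent representations of a cyclic quiver with $p$ vertices. A class in $\operatorname{Ext}^1(Y,Y')$ is finite exactly when it annihilates a power of the radical. So the finite classes form the dual space of $\mathcal C(Y',\tau Y)/J$.

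**Proposition 3.1.** *There is an $O$-lattice $\mathcal M$ with $\mathcal M/t^n\cong Z_n$ in $\mathcal C$ for all $n\ge1$.*

We call such an $\mathcal M$ a *lattice of $\mathcal T$*.

*Proof.* The space $\mathcal C(Z_1,\tau Z_n)/J$ has dimension 1, so the finite classes in $\operatorname{Ext}^1(Z_n,Z_1)$ form a line. Pasting almost split triangles gives a triangle $Z_1\to Z_{n+1}\to Z_n$ whose first map has depth $pn$, and its class spans this line. A morphism $Z_{n-1}\to Z_n$ of depth $p$ becomes a monomorphism of uniserial representations in the mesh category. Restriction along it is therefore an isomorphism between the corresponding lines.

We construct exact sequences
$$0\to N_1\xrightarrow{j_n}N_{n+1}\xrightarrow{q_n}N_n\to0$$
with nonzero finite classes $\xi_n$, where $N_n\cong Z_n$ in $\mathcal C$, together with injections $\iota_n:N_n\to N_{n+1}$. Start with $N_1=Z_1$, any $\xi_1$, and $\iota_1=j_1$.

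Suppose that $\iota_{n-1}$ has depth $p$. Choose $\xi_n$ with $\xi_n\iota_{n-1}=\xi_{n-1}$. The pullback diagram gives $\iota_n$ with $\iota_nj_{n-1}=j_n$ and $q_n\iota_n=\iota_{n-1}q_{n-1}$. Since $j_n$ has depth $pn$, the map $\iota_n$ has depth $p$, and the induction continues.

Let $t$ act on $N_{n+1}$ as $\iota_nq_n$. Then $t^{n+1}=0$, its kernel is $N_1$, and $q_n$ commutes with $t$. So $N_{n+1}$ is free over $K[t]/t^{n+1}$, and we take $\mathcal M=\varprojlim N_n$. ∎

**Lemma 3.2.** *Let $\mathcal M$ be a lattice of $\mathcal T$, and let $Y$ be indecomposable. The torsion of $V^1_{\mathcal M}(Y)$ is $O/t^{\lfloor j/p\rfloor}$ if $Y=Z(i,j)$ with $0\le i<p$. It is zero if $Y\notin\mathcal T$. Moreover, the classes $\varepsilon_n$ are finite.*

*Proof.* The element $2[Z_n]-[Z_{n+1}]-[Z_{n-1}]$ is the sum of the mesh relations starting at $Z(i,j)$ with $0\le i<p$ and $pn\le j<pn+p$. Mesh relations are linearly independent modulo projectives, so Lemma 2.3 gives the first claim. Likewise $2[Z_n]-[Z_{2n}]$ is a sum of mesh relations. ∎

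## 4. The differential of a generic module

A module is *generic* if it is indecomposable, infinite-dimensional and of finite *endolength*, that is, of finite length over its endomorphism ring. We use the following result of Crawley-Boevey [CB1], [CB2, Sections 4 and 5].

**Theorem 4.1.** *There are finitely many generic modules of each endolength. Each generic module $G$ is the generic fibre, over $F=K(x)$, of a lattice $M$ over an open set $U\subseteq\mathbb A^1$, whose rank is the endolength of $G$. For $\lambda\in U$ the modules $M/(x-\lambda)^n$ form a homogeneous tube, with almost split sequences $\delta_n$. Distinct $\lambda$ give distinct tubes. In each dimension, almost all indecomposables arise in this way.*

Put $M_\lambda=M/(x-\lambda)$. We shrink $U$ freely, and "general" means outside a proper closed subset. Distinct generic modules share only finitely many $M_\lambda$. Otherwise they would become isomorphic over a field extension, contrary to the Krull–Schmidt–Azumaya theorem.

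Since $\varepsilon_\lambda$ is almost split, $\operatorname{tr}(h_\lambda\varepsilon_\lambda)\ne0$ exactly when $h_\lambda$ is invertible. Hence there is an invertible $\varphi\in H^{-2}(G,G)$ with
$$\theta(\varphi)=dx.$$
The map $e\mapsto\theta(\varphi e)/dx$ computes the eigenvalue of $e_\lambda$. So it is an algebra homomorphism $H^0(G,G)\to F$ with nilpotent kernel.

Thus $\varphi^r=auw$ with $a\in F^*$ and $w$ unipotent, and $w$ commutes with $\varphi$. In characteristic zero we replace $\varphi$ by $\varphi w^{-1/r}$. In positive characteristic we multiply $r$ by a power of the characteristic. So we may assume
$$\varphi^r=au.$$
The *differential* of $G$ is $(dx)^r/a$.

For a local parameter $t$ at $y\in\mathbb P^1$, put
$$\varphi_t=\frac{dt}{dx}\varphi,\qquad\psi=\frac{\varphi_t}{t},\qquad\kappa_y=\frac{v_y(a)}{r}+v_y\Bigl(\frac{dt}{dx}\Bigr).$$
The differential has a pole of order $r\kappa_y$ at $y$. Therefore
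$$\sum_{y\in\mathbb P^1}\kappa_y=2.\tag{4.1}$$
Also $\Theta(g\psi)=\operatorname{Res}(g\,dt/t)=g(0)$ for $g\in O_y$.

A *lattice at $(G,y)$* is an $O_y$-lattice $L$ with a stable isomorphism of its generic fibre onto $G\otimes_FF_y$. We give the *monomial* $t^n\psi^j$ the *valuation* $n+j(\kappa_y-1)$. For large $k$ the module $t^kH^*(L,L)$ is torsion-free. It contains all monomials of sufficiently large valuation, because $\psi^r\in F_yu$. We thereby regard these monomials as isogenies of $L$, and the identities among them hold over $O_y$.

**Lemma 4.2.** *Let $G,G'$ be generic modules with fields $F,F'$, and let $i$ be odd. The torsion of $H^i(G\otimes F',F\otimes G')$ over the principal ideal domain $F\otimes F'$ is zero if $G\ne G'$. If $G=G'$, it is the diagonal module $F$.*

*Proof.* Using $\varphi$, we may take $i=1$. Maximal ideals of $F\otimes F'$ correspond to irreducible curves in $U\times U'$ that dominate both factors. Near a general point $(\lambda,\mu)$ of such a curve, the complex $E$ splits into free terms and two-term complexes given by powers of the equation of the curve.

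So the torsion summands along this curve correspond to the blocks of $V^1_M(M'_\mu)$ at $\lambda$. By Lemma 3.2 there is one block, of size one, if $M_\lambda\cong M'_\mu$, and there is none otherwise. ∎

**Lemma 4.3.** *Let $k\supseteq K$ be a field. Every $k$-lattice $Y$ has the form*
$$(N\otimes k)\oplus\bigoplus_iG_i\otimes_{F_i}V_i.$$
*Here $N\in\operatorname{mod}A$, the $G_i$ are distinct generic modules, and the $V_i$ are $F_i\otimes k$-modules of finite dimension over $k$.*

*Proof.* By Theorem 4.1, each module variety is covered by the images of finitely many morphisms describing the possible direct sum decompositions. Surjectivity survives base change, so such a decomposition exists over $\bar k$.

Let $V_i$ be the torsion of $H^1(G_i\otimes k,F_i\otimes Y)$. By Lemma 4.2, $V_i\otimes_k\bar k$ is the module occurring in that decomposition. The Noether–Deuring theorem finishes the proof. ∎

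**Lemma 4.4.** *Let $L,L'$ be lattices at $(G,y),(G',y')$. There is a constant $C$ with the following properties. Let $D$ be a monomial isogeny of $L'$ of sufficiently large valuation $\nu$, with cone $W$, and let $i$ be odd.*

1. *The module $t^C\operatorname{tors}V^i_L(W)$ is cyclic of length at most $\nu+C$. It is zero if $(G,y)\ne(G',y')$.*
2. *If $L=L'$, then $t^m\gamma\ne0$ for $m\le\nu-C$.*

*Proof.* Extend $L$ and $L'$ to $S=K[[t,t']]$ along $t$ and $t'$ respectively, and let $\mathcal H^*$ be the module of morphisms between the extensions. Then $V^i_L(W)$ is an extension of a kernel of $D$ on $\mathcal H^*$ by the cokernel of $D$ in $\mathcal H^i$.

Up to units and powers of $u$ we have $D=t'^ND'$, with $D'$ in a fixed finite set and $N=\nu+O(1)$. For large $N$, the kernel of $D$ is the $t'$-power torsion submodule. The kernel of $\operatorname{Coker}D\to\mathcal H^i/t'^N$ is the cokernel of $D'$ on $\mathcal H^*$ modulo that submodule. Both are finitely generated over $K[[t]]$ and independent of $N$, so a fixed power of $t$ kills their torsion.

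It remains to treat $\mathcal H^i/t'^N$. We apply Lemma 4.2 and the structure theorem [Bo, VII, §4]. Up to a map with kernel and cokernel of finite length, $\mathcal H^i$ is a direct sum of a free module, modules $S/t^k$ and $S/t'^k$, and at most one copy of $S/(t-t')$. The last summand occurs only if $(G,y)=(G',y')$. This proves (1).

For (2), suppose that $t^m\gamma=0$ and that $t^{-m}D\psi$ is defined over $O_y$. Then $\gamma D\psi=0$, so $\pi D\psi\partial=0$ by (2.2). But this morphism has trace $\Theta(\psi)=1$. ∎

**Proposition 4.5.** *A lattice $\mathcal M$ of a tube $\mathcal T$ of rank $p$ is a lattice at some pair $(G,y)$. The pair depends only on $\mathcal T$ and determines $\mathcal T$. Moreover, $\kappa_y=1-1/p$.*

*Proof.* Call the parameter of $\mathcal M$ now $s$, and apply Lemma 4.3 over $k=K((s))$. If all $V_i$ vanished, $\mathcal M$ would be isogenous to a constant lattice. The blocks of $V^1_{\mathcal M}(Y)$ would then be uniformly bounded, contrary to Lemma 3.2. So the generic fibre has a summand $G\otimes_FV$ with $V$ indecomposable.

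The eigenvalues of $x$ on $V$ are conjugate and specialize to one point $y$. Thus $V$ contains a $K[[s]]$-lattice $\mathcal V$ stable under $O_y=K[[t]]$. Let $d$ and $e$ be its ranks over $K[[s]]$ and $K[[t]]$. For a lattice $L$ at $(G,y)$ we have
$$V^1_{L\otimes_{O_y}\mathcal V}(Y)=V^1_L(Y)\otimes_{O_y}\operatorname{Hom}_{K[[s]]}(\mathcal V,K[[s]]).$$
Take $Y=L/t^n$. By Lemma 4.4(2), this module has a torsion submodule of length at least $en-O(1)$ with $d$ generators over $K[[s]]$. So does $V^1_{\mathcal M}(Y)$, since $L\otimes_{O_y}\mathcal V$ is a summand of $\mathcal M$ up to isogeny. By Lemma 3.2, some at most $d$ indecomposable summands of $L/t^n$ lie in $\mathcal T$ and have total quasi-length at least $pen-O(1)$.

Put $\beta(Y)=\dim\mathcal C(Y,A/\operatorname{rad}A)$. For a lattice $L$, let $\beta(L)$ be the rank of $V^0_L(A/\operatorname{rad}A)$. Then
$$\beta(L/t^n)=n\beta(L)+O(1),\qquad\beta(Z(i,j))=(j-i)\beta(\mathcal M)/p+O(1).$$
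Hence $e\beta(\mathcal M)\le\beta(L)$. On the other hand $\beta(\mathcal M)\ge d\beta(L)>0$, with equality only if the other summands of the generic fibre are projective. So $d=e=1$, and $\mathcal M$ is a lattice at $(G,y)$.

Two lattices of one tube have the same pair, by Lemmas 3.2 and 4.4(1). Two lattices at one pair are isogenous, so they belong to the same tube by Lemma 3.2.

To compute $\kappa_y$, let $n$ be large. The ring $\operatorname{End}(Z_n)/J$ is a truncated polynomial ring of dimension $n$, generated by a morphism of depth $2p$. Over it, $\mathcal C(Z_n,\tau Z_n)/J$ is free on a generator $g$ of depth $2(p-1)$. The class $\varepsilon_n$ is finite and $t^{n-1}\varepsilon_n\ne0$. Hence $t$ has depth $2p$, and $\operatorname{tr}(t^{n-1}g\varepsilon_n)\ne0$.

Choose $m$, independent of $n$, such that $h=t^m\varphi_t$ is one of our isogenies of $\mathcal M$. Then $\operatorname{tr}(t^ih\varepsilon_n)=\operatorname{Res}t^{i+m-n}dt$. It follows that $h$ acts on $Z_n$ with depth $2(pm+p-1)$. Depths of these morphisms add as long as their sum is less than $2pn$. Since $h^r$ is a unit times $t^{rm+r\kappa_y}u$, we obtain $pm+p-1=p(m+\kappa_y)$. ∎

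## 5. The poles of the differential

We now show that every point either belongs to a tube or has $\kappa_y=1$. Fix a lattice $L$ at $(G,y)$, and write $\kappa=\kappa_y$ and $O=O_y$.

**Lemma 5.1.** *Let $D$ be a monomial isogeny of $L$ of sufficiently large valuation $\nu$, with cone $W$. Then $\eta=\pi D\psi\partial$ is the almost split class of an indecomposable summand of $W$.*

*Proof.* By Lemma 4.4, after enlarging $C$, we have $t^C\operatorname{tors}V^1_L(W)\subseteq O\gamma$. So for $e\in\operatorname{End}_{\mathcal C}(W)$ there is $s(e)\in t^{-C}O$ with
$$t^Ce\gamma=t^Cs(e)\gamma.$$
It is unique modulo $t^{\nu-2C}$, and $s(ee')\equiv s(e)s(e')$ modulo $t^{\nu-3C}$.

If some $s(e)$ had a pole, we could choose one of maximal order, and $s(e^2)$ would have a larger pole. Thus $e\mapsto s(e)(0)$ is an algebra homomorphism to $K$. Since $D\psi$ is divisible by $t^C$, (2.2) and Lemma 2.1 give
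$$\operatorname{tr}(e\eta)=\Theta(s(e)\psi)=s(e)(0).$$
This is the assertion. ∎

**Proposition 5.2.** *If $\kappa<1$, then $(G,y)$ is the pair of a stable tube.*

*Proof.* Fix a large $N$ and put $D_k=t^N\psi^{-k}$ for $k\ge0$. The valuations $N+k(1-\kappa)$ tend to infinity.

Let $Y$ be indecomposable, and suppose that $V^1_L(Y)$ has a block of size $n>N$. Choose $k$ maximal such that $vD_k\ne0$ for some torsion element $v\in V^*_L(Y)$ of odd degree. Then $vD_{k+1}=0$. By (2.1), $v=f\gamma$ for a morphism $f$ of even degree from the cone $W$ of $D_{k+1}$ to $Y$.

Let $\eta=\pi D_k\partial$ be the class in Lemma 5.1. If $f\eta=0$, then $vD_k=v'D_{k+1}$ for some $v'$, by (2.2). This $v'$ is torsion, contradicting the maximality of $k$. Hence $f\eta\ne0$, and $Y$ is a $\tau$-translate of a summand of $W$.

By Lemma 4.4, $V^1_L(Y)$ has only one block of size greater than $C$. Using $\varphi$, we see that all blocks in odd degrees have size at most $n+O(1)$. So $k$ is bounded in terms of $n$, and there are only finitely many such $Y$. By Lemma 2.3, $\delta_n$ is finite for all $n>N$.

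For a tube $\mathcal T$, the total quasi-length of the summands lying in $\mathcal T$ is additive on almost split sequences. It is therefore additive on finite sequences. So if $L/t^n$ has no summand in $\mathcal T$ and $n>N$, then neither has $L/t^{n+1}$. Thus the summands of all $L/t^n$ lie in finitely many tubes.

By Lemma 4.4(2), infinitely many indecomposables occur among these summands. Some tube therefore contains summands of unbounded quasi-length. For its lattice $\mathcal M$, the modules $V^1_{\mathcal M}(L/t^n)$ have unbounded blocks. By Lemma 4.4(1), $\mathcal M$ is a lattice at $(G,y)$. ∎

To exclude higher poles we use the following consequence of tameness.

**Lemma 5.3.** *Let $Y$ be a lattice over an open subset of the line with coordinate $s$. If $e\in H^{-2}(Y,Y)$ is nilpotent, then $\theta(e)=0$.*

*Proof.* By Lemma 4.3, after shrinking the base, $Y$ is a direct sum of a constant lattice and of the cones $W_i$ of maps $x-\xi_i(s)$ on $M_i^{n_i}$. Here the $M_i$ belong to distinct generic modules, and the matrices $\xi_i(s)$ have no constant eigenvalue.

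Fix a general $s$. The deformation class of $Y$ at $s$ is $\pm\sum_i\pi_i\xi_i'\partial_i$, where $\xi_i'=d\xi_i/ds$. The other summands of $Y_s$ avoid the tubes that meet $W_i$. By Lemma 3.2, the torsion of $V^{-1}_{M_i^{n_i}}(Y_s)$ at the eigenvalues of $\xi_i$ therefore has dimension $n_i^2$.

This torsion contains $\gamma_i\varphi b$ for every constant matrix $b$. For constant matrices $b,h$, Lemmas 2.1 and 2.2, applied at each eigenvalue, give
$$\operatorname{tr}(\pi_i\varphi bh\partial_i)=\sum\operatorname{Res}\operatorname{Tr}\bigl((x-\xi_i)^{-1}bh\bigr)dx=\operatorname{Tr}(bh),$$
where $\operatorname{Tr}$ is the matrix trace. Hence $b\mapsto\gamma_i\varphi b$ is a bijection onto the torsion.

It follows that $e\gamma_i=\gamma_i\varphi e_i$ for a unique matrix $e_i$, which depends rationally on $s$. This matrix is nilpotent. It commutes with $\xi_i$, because $\gamma_i(x-\xi_i)=0$. By (2.2),
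$$\theta(e)=\pm\sum_i\operatorname{Tr}(e_i\,d\xi_i).$$
A change of basis alters $d\xi_i$ by a commutator with $\xi_i$, which does not affect this trace. In a basis adapted to the kernels of the powers of $e_i$, the matrix $e_i\,d\xi_i$ is strictly block triangular. So $\theta(e)=0$. ∎

**Proposition 5.4.** *We have $\kappa\le1$.*

*Proof.* Suppose $\kappa>1$. Choose a large $m$, nonzero in $K$, such that $\psi^m$ is an isogeny of $L$. Put $\mathbf L=\bigoplus_{i=0}^{m-1}\tau^iL$.

Define $e\in H^{-2}(\mathbf L,\mathbf L)$ cyclically. Its components are the identities $\tau^iL\to\tau(\tau^{i-1}L)$ for $0<i<m$, and $\psi^m:L\to\tau^mL$. Then $e^m=\psi^m$. Over $F_y$, the morphism $w=\psi e^{-1}$ commutes with $e$ and satisfies $w^m=1$.

For large $N$, the morphism
$$D=t^N(1+sw)$$
is defined over $O\otimes B$, where $B=K[s,(1-(-s)^m)^{-1}]$. It commutes with $e$ and becomes invertible after inverting $t$. Its cone, divided by a projective sublattice of full rank, is a module $Y$ killed by a power of $t$. It has projective dimension at most one over $O\otimes B$, so it is a $B$-lattice.

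Let $\bar e$ be an endomorphism of $Y$ induced by $e$. We have $e^{mr}=gu^m$ with $g\in tO$. The difference $\bar e^{mr}-gu^m$ is killed by $\pi$ and by $\partial$, so it has square zero. Hence $\bar e$ is nilpotent.

But at $s=0$ the function $\theta(\bar e)/ds$ takes the value
$$\pm\operatorname{tr}(\pi e\,t^Nw\,\partial)=\pm\Theta(ew)=\pm\Theta(\psi\cdot1_{\mathbf L})=\pm m\ne0.$$
This contradicts Lemma 5.3. ∎

We define the *weight* of $(G,y)$ by $\kappa_y=1-1/w_y$.

## 6. Generic modules with finite weights

In this section $G$ is a generic module all of whose weights are finite. Let $\mathcal T_y$ be the tube at $y$, and fix a lattice $\mathcal M_y$ of it. For $y\in U$ we take the completion of $M$, and we assume that $\varphi$ is invertible over $U$. By (4.1), the weights define a weighted projective line $\mathbb X$ of tubular type. We construct a full functor from $\mathcal C$ to vector bundles on $\mathbb X$.

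Put $V(Y)=V^0_G(Y)$. For a cofinite set $U_0\subseteq U$, let $R(Y)\subseteq V(Y)$ be spanned by the composites $fv$ with
$$v\in V(M_\mu),\qquad f\in\mathcal C(M_\mu,Y),\qquad\mu\in U_0.$$
This subspace stabilizes as $U_0$ shrinks, and we always take $U_0$ small enough. Define
$$T(Y)=V(Y)/R(Y).$$

A morphism $M_\lambda\to M_\mu$ comes from $V^0_M(M_\mu)$ exactly when it is not invertible, by Lemma 3.2 and the almost split property of $\varepsilon_\lambda$. So the fibre of $T(Y)$ at a general $\lambda$ is
$$T_\lambda(Y)=\mathcal C(M_\lambda,Y)\Big/\sum_{\mu\in U_0}\mathcal C(M_\mu,Y)\operatorname{rad}(M_\lambda,M_\mu).\tag{6.1}$$

**Lemma 6.1.** *If $V(Y)\ne0$, then $T(Y)\ne0$.*

*Proof.* Suppose $T(Y)=0$. Apply (6.1) repeatedly, shrinking $U_0$ each time. For general $\lambda$, every morphism $M_\lambda\to Y$ is then a sum of composites involving arbitrarily many non-isomorphisms between modules $M_\mu$. It vanishes by the Harada–Sai lemma, so $V(Y)=0$. ∎

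For each $y$ we filter $T(Y)\otimes_FF_y$ as follows. The term with index $s\in w_y^{-1}\mathbb Z$ is spanned over $O_y$ by the images of
$$t^nv\varphi_t^{\,j},\qquad v\in V^{2j}_{\mathcal M_y}(Y),\quad n+j\kappa_y\ge s.$$
It suffices to take $0\le j<r$, so these terms are $O_y$-lattices in the usual sense. For $y\in U$ they come from $V^0_M(Y)$. Thus $T(Y)$ is a parabolic bundle, that is, a vector bundle on $\mathbb X$ [Le], and $T$ is a functor. Composition with $\varphi_t$ gives an isomorphism of vector spaces $T(Y)\to T(\tau Y)$ that shifts the filtration at $y$ by exactly $\kappa_y$.

**Proposition 6.2.** *The functor $T$ is full.*

*Proof.* Let $\alpha:T(Y')\to T(Y)$ be a morphism of bundles. Choose $U_0$ small enough for $Y$, $Y'$ and $\tau Y'$. Choose a cofinite $U_1\subseteq U_0$ on which (6.1) holds for $Y$ and $Y'$.

Consider finitely many triples $\lambda_i\in U_1$, $g_i\in T_{\lambda_i}(Y)^*$, $f_i\in\mathcal C(M_{\lambda_i},Y')$ such that
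$$\sum_ig_i(kf_i)=0\quad\text{for all }k\in\mathcal C(Y',Y).$$
It suffices to show that $\sum_ig_i(\alpha f_i)=0$. Indeed, linear algebra then gives one $k$ with $g(kf)=g(\alpha f)$ for all triples, so that $T(k)=\alpha$.

Put $X=\bigoplus_iM_{\lambda_i}$ and $f=(f_i):X\to Y'$. By duality, the $g_i$ correspond to a morphism $\hat g\in H^{-1}(Y,X)$, and our assumption says that $f\hat g=0$. Let
$$0\to\tau X\to\tilde Y\to Y\to0$$
have class $\hat g$. Then $\tau f$ extends to $h:\tilde Y\to\tau Y'$.

By (6.1), $\hat g$ kills every morphism $M_\mu\to Y$ with $\mu\in U_1\setminus\{\lambda_i\}$. So these morphisms lift to $\tilde Y$, and so do all elements of $V(Y)$. Lifting and composing with $h$ defines an $F$-linear map
$$b:T(Y)\to T(\tau Y').$$
It is well defined for two reasons. The ambiguity of a lift passes through $\tau X\cong X$, so it is sent into $R(\tau Y')$. The generators of $R(Y)$ are also sent there, since the morphisms $M_\mu\to Y$ lift.

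We apply the residue theorem to the rational form
$$\Xi=\operatorname{Tr}(\alpha\varphi^{-1}b)\,dx=\operatorname{Tr}(\alpha\varphi_t^{-1}b)\,dt.$$

Let $y$ differ from all $\lambda_i$. By Lemma 3.2 and Proposition 4.5, $V^*_{\mathcal M_y}(X)$ is torsion-free in odd degrees. The obstruction to lifting an element of $V^{2j}_{\mathcal M_y}(Y)$ vanishes generically, hence vanishes. So $b$ preserves the filtrations at $y$, and $\alpha\varphi_t^{-1}b$ lowers them by at most $\kappa_y<1$. Its trace has valuation greater than $-1$, and $\Xi$ is regular at $y$.

Now let $y=\lambda$ be one of the $\lambda_i$, and put $t=x-\lambda$. Represent $v\in V^0_{\mathcal M_y}(Y)$ by a cocycle, and lift it to a cochain $z$ with values in $\tilde Y$. Its differential $dz$ takes values in $\tau X$ and represents $\pm\hat gv$. This class is torsion, so by Lemma 3.2 we have $t\,dz=dw$ for a cochain $w$ with values in $\tau X$. Then $tz-w$ is a cocycle lifting $tv$.

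Modulo $t$, the cochain $w$ gives a morphism $M_\lambda\to\tau X$ whose Bockstein is $\pm\hat gv$. The reduction of a Bockstein is composition with $\pm\varepsilon_\lambda$. So for $\lambda_i=\lambda$ the component $w_i$ satisfies $\operatorname{tr}(w_i\varepsilon_\lambda)=\pm g_i(v)$, that is,
$$w_i\equiv\pm g_i(v)\varphi_\lambda\pmod{\operatorname{rad}}.$$
The other components are radical. Therefore $\varphi^{-1}b$ has at most a simple pole at $\lambda$, with residue $\pm\sum_{\lambda_i=\lambda}f_i\otimes g_i$. The sign does not depend on $\lambda$. The residue theorem now gives $\sum_ig_i(\alpha f_i)=0$. ∎

Consequently, if $Y$ is indecomposable and $T(Y)\ne0$, then $T(Y)$ is indecomposable and determines $Y$ among the indecomposable modules.

**Lemma 6.3.** *Let $\mathcal X$ be the union of the tubes $\mathcal T_y$ and $\mathcal T_y[1]$. Every indecomposable non-projective $Y\notin\mathcal X$ has $T(Y)\ne0$ or $T(Y[1])\ne0$.*

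*Proof.* Let $\mathcal N$ be the set of counterexamples, and let $N\in\mathcal N$. By Lemmas 6.1 and 3.2, $V^*_{\mathcal M_y}(N)$ is both torsion and torsion-free, hence zero. The function $\dim H^i(-,N)$ is additive on $\mathcal T_y$ and vanishes at $Z_1$. So it vanishes on $\mathcal T_y$, and $N$ is orthogonal to $\mathcal X$.

Let $Y$ be indecomposable with $T(Y)\ne0$, and complete any $f:N\to Y$ to a triangle $N\to Y\to Y'$. By the orthogonality just proved, $T(Y)\to T(Y')$ is an isomorphism. By Proposition 6.2, $Y\to Y'$ is a section, so $f=0$.

Shifting and using duality, we see that there are no nonzero morphisms between $\mathcal N$ and its complement. As $A$ is connected, all simple modules lie on one side. Every nonzero object maps nontrivially to a simple module, so the other side is empty. Since $\mathcal X$ is nonempty, $\mathcal N=\emptyset$. ∎

**Proposition 6.4.** *The algebra $A$ has $O(d^2)$ generic modules of endolength at most $d$.*

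*Proof.* We first bound the size of $T(Y)$. Extend $M$ to a lattice $\bar M$ over $\mathbb P^1$. Each term of $E(\bar M,Y)$ is a sum of $O(\dim Y)$ line bundles from a fixed finite list. So the bundle $\mathcal Z(Y)$ of $0$-cocycles has rank and degree $O(\dim Y)$, and the slopes of its subbundles are uniformly bounded above.

The kernel of $\mathcal Z(Y)\to T(Y)$ is generically generated by images of $E^{-1}(\bar M,Y)$ and of the bundles $\mathcal Z(M_\mu)$. Their line bundle summands have degrees uniformly bounded below. Hence the image of $\mathcal Z(Y)$ has rank and degree $O(\dim Y)$. The filtrations on $T(Y)$ differ from this image only outside $U$, and there by bounded powers of $t$. Thus $T(Y)$ has rank and degree $O(\dim Y)$.

Let $G'$ be another generic module, with family $M'$. For general $\mu$, the bundles $T(M'_\mu)$ form an algebraic family. Indeed, $R(Y)$ can be computed by taking the intermediate parameter in its definition to be transcendental, clearing denominators and taking coefficients. The remaining steps take cohomology and images. So the construction can be performed over $K(\mu)$, and it commutes with general specialization.

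On $\mathbb X$, the indecomposable bundles of given rank and degree consist of finitely many bundles and at most one family parametrized by a cofinite subset of $\mathbb P^1$ [LM]. If the bundles $T(M'_\mu)$ are nonzero, they are indecomposable and pairwise non-isomorphic. By constructibility they fill a cofinite part of such a family.

Distinct generic modules of this kind therefore have distinct pairs (rank, degree). Only $O(d^2)$ pairs occur in endolength at most $d$. The same argument applies to $T(M'_\mu[1])$.

By Lemma 6.3, the remaining generic modules have their general members in $\mathcal X$. Their endolength is the dimension of a general $M_\lambda$ or $M_\lambda[1]$, so there are finitely many of them. ∎

## 7. Proofs of Theorems 1 and 2

*Proof of Theorem 2.* Propositions 4.5, 5.2 and 5.4 show that $w_y$ is a positive integer or $\infty$, and they give (1). Statement (2) is (4.1). Statement (3) follows from Proposition 6.4 and Theorem 4.1. ∎

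*Proof of Theorem 1(1),(2).* By Theorem 2(3), every generic module has weights $(2,2,\infty)$ or $(\infty,\infty)$. By Theorem 2(1), every stable tube has rank at most 2. This proves (1).

Suppose that $\Omega^2S\cong S$ for a simple module $S$ with projective cover $P$. Then $\operatorname{rad}P\cong P/\operatorname{soc}P$, so the only arrow at the corresponding vertex is a single loop. This makes $A$ a local Nakayama algebra, which is impossible. Hence all simple modules have period 4. The statement on bimodules follows from [GSS, Theorem 1.4 and its proof]. ∎

## 8. The bimodule period in characteristic zero

In this section $\operatorname{char}K=0$ and $A$ has non-polynomial growth. We first assume that $A$ has period 4, so that we may take $r=2$. The proposition obtained will then be applied to a covering.

The differential $(dx)^2/a$ of a generic module $G$ has double poles at the points of infinite weight, and at most simple poles elsewhere. For weights $(\infty,\infty)$ it is a multiple of $(dx/x)^2$ in a suitable coordinate. So in both cases the leading coefficient at the double poles is a well-defined scalar. Let $\rho(G)$ be its class in $K^*/(\mathbb Q^*)^2$.

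**Proposition 8.1.** *The class $\rho(G)$ is independent of $G$.*

*Proof.* Give each indecomposable module the class of the generic module of its tube. Since $G[1]$ has the same differential as $G$, this class is invariant under shifts. As $A$ is connected, it suffices to show that indecomposables $Y,Y'$ of different classes have $H^*(Y,Y')=0$.

Suppose not. The functions $\dim H^i(-,Y')$ are additive on the tube of $Y$. By Lemma 3.2, we may therefore replace $Y$ by a general member $M_\lambda$ of its family, and then $Y'$ by a general $M'_\mu$. After a shift, the spaces $\operatorname{Ext}^1(M_\lambda,M'_\mu)$ form a nonzero vector bundle $\mathbf H$ over an open subset of $U\times U'$.

The operator $f\mapsto\varphi'f\varphi^{-1}$ has square $a'/a$. Over a cover on which $c=\sqrt{a'/a}$ is defined, $\mathbf H$ splits into eigenbundles $\mathbf H_c\oplus\mathbf H_{-c}$. By Nakayama's lemma, the subbundle
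$$\mathbf R=\operatorname{rad}\operatorname{End}(M'_\mu)\,\mathbf H+\mathbf H\,\operatorname{rad}\operatorname{End}(M_\lambda)$$
is proper. Choose the sign of $c$ so that $\mathbf H_c\not\subseteq\mathbf R$. Let $f\in\mathbf H_c$ be general, with middle term $Z$.

A tangent vector to the total space of $\mathbf H$ at $f$ gives a first-order deformation of $Z$. Write the action of $A$ on $Z=M'_\mu\oplus M_\lambda$ in blocks. If the deformation is trivial, the off-diagonal block of a trivialization is a homomorphism $g:M'_\mu\to M_\lambda$ with
$$gf=\pm d\lambda\cdot\varepsilon_\lambda,\qquad fg=\pm d\mu\cdot\varepsilon'_\mu.$$
Multiplying by $\varphi$ and $\varphi'$ and taking traces gives $d\mu=\pm c\,d\lambda$.

Conversely, choose $g$ such that the form $\operatorname{tr}(\varphi g\,\cdot\,)$ on $\mathbf H$ vanishes on $\mathbf R$ and takes the value 1 at $f$. Then $gf=\varepsilon_\lambda$ and $fg\in K\varepsilon'_\mu$. Infinitesimal conjugation by $g$ produces a tangent vector with $d\lambda\ne0$ whose deformation is trivial.

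Write this vector as $\xi+\delta$, with $\xi$ tangent to $\mathbf H_c$ and $\delta\in\mathbf H_{-c}$ vertical. Near $f$ in $\mathbf H_c$, the morphisms $\varphi'$ and $c\varphi$ extend to an automorphism of $Z$ of degree $-2$. This automorphism commutes with the deformation class of $\xi$ and anticommutes with that of $\delta$. So both classes vanish.

By generic smoothness, there is a curve in $\mathbf H_c$ on which the isomorphism class of $Z$ is constant and $\lambda$ is not. On this curve,
$$(d\lambda)^2/a=(d\mu)^2/a'.$$
Take a point of its smooth completion lying over a point of infinite weight of $G$. Both sides have a double pole there, so the point also lies over a point of infinite weight of $G'$. Pullback multiplies a leading coefficient by the square of the ramification index. Hence $\rho(G)=\rho(G')$, a contradiction. ∎

*Proof of Theorem 1(3).* We now drop the assumption of period 4 and write $\Omega^4_{A^e}(A)\cong A_\sigma$. We may assume that $\sigma$ fixes a complete set of primitive idempotents.

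Some power of $\sigma$ is inner, as $A$ is periodic. So the identity component of the Zariski closure of $\langle\sigma\rangle$ consists of inner automorphisms. It is divisible, hence a direct factor of that closure. We may therefore assume that $\sigma$ has finite order.

Its eigenspaces grade $A$ by a finite group $\Gamma$ of roots of unity. We choose the arrows and the bimodule isomorphism homogeneous. For a graded module $Y$, this isomorphism gives an invertible $v_Y\in H^{-4}(Y,Y)$. By naturality, conjugation by $v_Y$ is the action of $\sigma^{\pm1}$ on $H^*(Y,Y)$.

Take $Y=S$ simple, with projective cover $P$. Conjugation by $v_S$ fixes $v_S$. By the symmetry of $\operatorname{tr}$, it also fixes $H^{-1}(S,S)\cong\operatorname{soc}P$. Thus the bimodule isomorphism has trivial degree, and $\sigma$ is the identity on $\operatorname{soc}A$. Averaging, we obtain a $\sigma$-invariant symmetrizing form.

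The Galois covering $\tilde A$ defined by the grading is therefore symmetric. Every module over either of $A$, $\tilde A$ is a summand of the module obtained by passing to the other algebra and back. So the connected components of $\tilde A$, which are all isomorphic, are tame of non-polynomial growth.

The bimodule isomorphism lifts to $\tilde A$. The lift of $\sigma$ is inner: it is conjugation by the unit which multiplies the idempotents of level $\zeta\in\Gamma$ by $\zeta$. Hence $\tilde A$ has period 4. The covering transformation $\zeta$ preserves $\operatorname{tr}$ and multiplies the resulting periodicity morphism $u$ by $\zeta^{\pm1}$. It therefore multiplies the classes $\rho(G)$ by $\zeta^{\pm1}$.

If $\zeta$ is the degree of a closed walk in the quiver of $A$, then it preserves a connected component of $\tilde A$. Proposition 8.1 gives $\zeta\in(\mathbb Q^*)^2$, so $\zeta=1$. Thus all closed walks have trivial degree, and $\sigma$ is conjugation by a linear combination of the primitive idempotents. Hence $\Omega^4_{A^e}(A)\cong A$. Since the simple modules have period 4, so has $A$. ∎
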